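\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hex}{\mathcal{H}}
\newcommand{\Disk}{\mathcal{B}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{\bf Optimal band gaps in high contrast planar crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We maximize the first band gap of a 2-d photonic crystal over all arrangements of material, in the limit of large contrast $k$. The gap is measured by the ratio of its squared edge frequencies. For H-polarized waves on the triangular lattice the largest ratio is $(c+o(1))\sqrt k$. We identify $c$ and show that the regular honeycomb attains it. Other lattices can improve $c$ by at most an explicit factor, which is numerically below $1.01$. For E-polarized waves the largest ratio is $2\log k-2\log\log k+C+o(1)$, with $C$ explicit for every lattice. The triangular lattice is best, and the optimal rods have the graded profile of Maxwell's fish-eye lens. No E-polarized gap of any index has ratio above $2\log(2k)+4$.
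\end{abstract}

\section{Introduction}
\label{introduction}

A periodic arrangement of dielectrics can forbid wave propagation over an interval of frequencies. The basic design problem is to find the arrangement that makes this interval widest. We study it for planar crystals of high contrast, with no assumption on the geometry.

Let $\Gamma\subset\R^2$ be a lattice whose period cell $Y$ has unit area, and let $\Gamma^\star$ be the reciprocal l attice. A crystal of contrast $k$ is a measurable $\Gamma$-periodic permittivity with $1\le\varepsilon\le k$. Up to a constant factor in $\lambda=\omega^2$, the H-polarized waves satisfy
\begin{equation}
-\nabla\cdot a\nabla u=\lambda u,\qquad a=k/\varepsilon\in[1,k].
\label{Hproblem}
\end{equation}
This equation also describes sound in a fluid of variable density. The E-polarized waves satisfy
\begin{equation}
-\Delta u=\lambda\varepsilon u.
\label{Eproblem}
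\end{equation}
Under the condition $u(x+\gamma)=e^{i\alpha\cdot\gamma}u(x)$, $\gamma\in\Gamma$, each problem has eigenvalues $\lambda_1(\alpha)\le\lambda_2(\alpha)\le\cdots$, and their ranges are the spectral bands. We write
\[
R_n=\frac{\min_\alpha\lambda_{n+1}(\alpha)}{\max_\alpha\lambda_n(\alpha)}.
\]
The $n$th gap is open when $R_n>1$. The ratio is invariant under dilations, and the usual gap-midgap ratio is an increasing function of it. We denote $R_1$ by $R^H$ for \eqref{Hproblem} and by $R^E$ for \eqref{Eproblem}.

The existence of gaps at high contrast is well understood. Figotin and Kuchment \cite{FK} opened gaps with thin dielectric walls, and Hempel and Lienau \cite{HL} with fixed inclusions. Lipton and Viator \cite{LV} gave explicit conditions on geometry and contrast that open a gap for \eqref{Hproblem}, and proposed shape optimization as the next step. In one dimension the Bragg stack is optimal \cite{Osting}. In the plane the problem has been studied mainly by computation \cite{CD1,CD2,KOY}; see \cite{RT} for upper bounds, \cite{KO} for Schr\"odinger operators, and \cite{Men,Itin} for computations in three dimensions. Sigmund and Hougaard \cite{SH} conjectured that optimal crystals come from optimal centroidal Voronoi tessellations. For the first gap their conjecture predicts a honeycomb of walls in H-polarization and a triangular array of elliptic rods in E-polarization. We know of no earlier proof that a particular planar crystal is optimal, even asymptotically.

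Let $\Gamma_\triangle$ be the triangular lattice, $\Hex$ its hexagonal Voronoi cell, and $\Disk$ the disk of unit area. Let $\mu(\cdot)$ denote the first nonzero Neumann eigenvalue, and set
\[
c_\Hex=\frac{\pi\sqrt{\mu(\Hex)}}{3\sqrt[4]{12}},\qquad
c_\Disk=\frac{\pi\sqrt{\mu(\Disk)}}{3\sqrt[4]{12}}=1.836\ldots.
\]
All asymptotic statements refer to $k\to\infty$.

\begin{theorem}{Optimality of the honeycomb}
\label{honeycomb}
\begin{enumerate}
\item On the lattice $\Gamma_\triangle$,
\[
\sup_\varepsilon R^H=(c_\Hex+o(1))\sqrt k.
\]
This value is attained by a two phase honeycomb whose dielectric walls have thickness $\pi/\sqrt{k\mu(\Hex)}$ and are narrowed at the junctions.
\item Consider any crystals on $\Gamma_\triangle$ with $R^H/\sqrt k\to c_\Hex$, and let $\alpha$ be a corner of the Brillouin zone. Up to translations and phases, the normalized first Bloch wave converges in $L^2_{loc}$ to the function equal to $e^{i\alpha\cdot\gamma}$ on $\Hex+\gamma$.
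\item Over all lattices, $\sup_{\Gamma,\varepsilon}R^H\le(c_\Disk+o(1))\sqrt k$.
\end{enumerate}
\end{theorem}

The numerical value $\mu(\Hex)\approx10.5$, which no proof uses, gives $c_\Hex\approx1.82$. So the honeycomb is within one percent of the best crystal on any lattice.

For E-polarization introduce the quasi-periodic Green's function and its regular part,
\[
G_\alpha(x)=\frac1{|Y|}\sum_{\xi\in\alpha+\Gamma^\star}\frac{e^{i\xi\cdot x}}{|\xi|^2},\qquad
g_\Gamma(\alpha)=\lim_{x\to0}\big(2\pi G_\alpha(x)+\log|x|\big).
\]
Put $g(\Gamma)=\min_{\alpha\notin\Gamma^\star}g_\Gamma(\alpha)$ and
\[
\Phi(k)=2\log k-2\log\log k+2\log\frac\pi4-3.
\]

\begin{theorem}{Optimality of the fish-eye crystal}
\label{fisheye}
\begin{enumerate}
\item On every lattice $\Gamma$,
\[
\sup_\varepsilon R^E=\Phi(k)+4g(\Gamma)+o(1).
\]
The supremum is unchanged if $\varepsilon$ may take only the values $1$ and $k$.
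\item Over all lattices, $\sup_{\Gamma,\varepsilon}R^E=\Phi(k)+4g(\Gamma_\triangle)+o(1)$.
\item For any crystals within $o(1)$ of the supremum in part 2, the lattices converge to $\Gamma_\triangle$ up to rotation. Moreover, after translation,
\[
\frac{\varepsilon(ry)}k\rightharpoonup\frac1{(1+|y|^2)^2}\quad\hbox{weak-$\ast$ in }L^\infty(\R^2),\qquad r^2=\frac{4\log k}{\pi k}.
\]
\item Crystals made of one convex rod, contained in a fixed period cell, fall short of the supremum in part 1 by an amount that tends to infinity.
\end{enumerate}
\end{theorem}

Thus at high contrast the conjecture of \cite{SH} for the first E-polarized gap is right about the lattice and wrong about the rods. The next theorem shows that neither a more complicated cell nor a higher gap improves the leading term.

\begin{theorem}{A bound for every gap}\\
\label{universal}
For every lattice, every $k\ge1$ and every $n$, problem \eqref{Eproblem} satisfies $R_n\le2\log(2k)+4$.
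\end{theorem}

Our approach to Theorem \ref{honeycomb} has two parts. We first show that a crystal with a wide gap breaks into cells that tile the plane, and that the perimeter of the tile bounds the lower gap edge from below. This step combines the Modica--Mortola inequality \cite{MM} with the idea, familiar from improved Cheeger inequalities \cite{KLLOT}, of cutting a low mode into a test function for a higher one. We then bound the upper gap edge by folding the plane onto the hexagon. For Theorem \ref{fisheye} we show that the permittivity concentrates at a point, and we carry Hersch's argument \cite{Hersch} to the order at which the background material is felt. Both constructions bound the second band by a Neumann problem, as in \cite{HL,LV}.

The paper is organized as follows. Section \ref{tile} constructs the limit tile, section \ref{perimeter} bounds its perimeter, and section \ref{neumann} bounds its Neumann eigenvalue. Theorem \ref{honeycomb} is proved in section \ref{proofH}. Sections \ref{upperE} and \ref{lowerE} prove Theorem \ref{fisheye}. Section \ref{concluding} proves Theorem \ref{universal} and records what remains open. We use standard facts about sets of finite perimeter from \cite{Maggi}.

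\section{Walls and the Limit Tile}
\label{tile}

In this section and the next we consider a sequence of crystals, on lattices that may vary, with $k\to\infty$ and $R^H\ge\sqrt k$. We suppress the index and pass to subsequences freely. Write
\[
b=\max_\alpha\lambda_1(\alpha),\qquad\beta=\min_\alpha\lambda_2(\alpha),\qquad E(u)=\int a|\nabla u|^2.
\]
Comparison with $a\equiv k$ at $\alpha=0$ gives $\beta\le8\pi^2k/\sqrt3$. Hence
\begin{equation}
b/\sqrt\beta\le7,\qquad b/\beta\to0,\qquad b/k\to0.
\label{sizes}
\end{equation}

Fix $m=3\cdot10^4$ and set $\T_m=\R^2/m\Gamma$. On $\T_m$ the operator has $m^2$ eigenvalues in $[0,b]$, and all others are at least $\beta$. Let $\Pi$ be the orthogonal projection onto the span $V$ of the first $m^2$ eigenfunctions. Then
\begin{equation}
E(v)\le b\|v\|^2\quad(v\in V),\qquad\beta\|f-\Pi f\|^2\le E(f).
\label{split}
\end{equation}
For $\Gamma$-periodic $f$, the projection $\Pi f$ is the mean of $f$.

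\begin{lemma}
\label{cutoff}
There are functions $\chi:\T_m\to[0,1]$ with $E(\chi)=O(b)$ such that the $m^2$ translates $\chi_\gamma=\chi(\cdot-\gamma)$ are nonzero on disjoint sets, and $\sum\chi_\gamma=1$ outside a set of measure $o(1)$. Moreover, if $f$ vanishes outside a set of measure $o(1)$, then
\begin{equation}
E(f)\ge(1-o(1))\beta\|f\|^2.
\label{thin}
\end{equation}
\end{lemma}
\begin{proof}
Let $\gamma_1,\gamma_2$ be a basis of $\Gamma$. Let $u_1,u_2$ be first Bloch waves, normalized on $Y$, with $u_j(x+\gamma_l)=e^{2\pi i\delta_{jl}/m}u_j(x)$. Put $\psi(z)=z/\max(1,|z|)$. The functions $|u_j|$ and $\psi(u_j)^m$ are $\Gamma$-periodic and have energy $O(b)$. By \eqref{split} they are within $o(1)$ of constants in $L^2$. After a change of phase both constants tend to $1$. So the distance from $u_j$ to the $m$th roots of unity tends to zero in measure.

Take a Lipschitz function $\phi:\mathbb C\to[0,1]$ equal to $1$ near $1$ and supported in $|\arg z|<\pi/m$. Then $\chi=\phi(u_1)\phi(u_2)$ has the stated properties.

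By \eqref{split}, $\|\chi_\gamma-\Pi\chi_\gamma\|\to0$, so the $\Pi\chi_\gamma$ form an asymptotically orthonormal basis of $V$. Every unit vector of $V$ is therefore within $o(1)$ of a function bounded by $2$. For $f$ as in the statement this gives $\|\Pi f\|=o(1)\|f\|$, and \eqref{thin} follows from \eqref{split}.
\end{proof}

The next lemma bounds the energy of a wall from below, whatever its internal structure.

\begin{lemma}{\rm Wall inequality.}\\
\label{wall}
Fix complex numbers $c_\gamma$, $\gamma\in\Gamma/m\Gamma$, whose distinct values $z$ are at least $d$ apart. Fix $0<\eta<d/2$. There are sets $U_z\subset\T_m$ with $\|1_{U_z}-\sum_{c_\gamma=z}\chi_\gamma\|_{L^1}\to0$ and
\[
\sum_z\Per(U_z)\le(1+o(1))\frac{2\pi}{(d-2\eta)^2}\,\frac b{\sqrt\beta}\sum_\gamma|c_\gamma|^2.
\]
\end{lemma}
\begin{proof}
Put $v=\Pi\sum c_\gamma\chi_\gamma$. Let $\Theta$ equal $0$ on $[0,\eta]$, equal $\pi/2$ on $[d/2,\infty)$, and be linear in between. Put $\theta=\Theta(\min_z|v-z|)$. By \eqref{split},
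\[
E(\theta)\le\frac{\pi^2}{(d-2\eta)^2}\,b\sum|c_\gamma|^2.
\]
Since $\|v-\sum c_\gamma\chi_\gamma\|\to0$, the function $\sin\theta$ vanishes outside a set of measure $o(1)$. We apply \eqref{thin} to $\sin\theta$ and the bound $a\ge1$ to $\cos\theta$:
\begin{align*}
E(\theta)=E(\sin\theta)+E(\cos\theta)
&\ge(1-o(1))\int\sin^2\theta\,\big(\beta+|\nabla\theta|^2\big)\\
&\ge(2-o(1))\sqrt\beta\int\sin^2\theta\,|\nabla\theta|.
\end{align*}
The disks $|v-z|<d/2$ are disjoint, so by the coarea formula the last integral is
\[
\int_0^{\pi/2}\sin^2s\,\sum_z\Per\{\Theta(|v-z|)<s\}\,ds.
\]
Choose $s$ at which the sum is at most its weighted mean, and use $\int_0^{\pi/2}\sin^2s\,ds=\pi/4$. The level sets for this $s$ are the required $U_z$.
\end{proof}

\begin{theorem}{\rm The limit tile.}\\
\label{limittile}
Along a subsequence the lattices converge to a lattice $\Gamma$ and $\beta/k\to\mu_\ast>0$. There is a bounded set $C$ of finite perimeter whose $\Gamma$-translates partition $\R^2$, such that $\chi$ converges in $L^1$ to the indicator function of the image of $C$ in $\T_m$, and
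\begin{equation}
\mu_\ast\int_C\Big|f-\int_Cf\Big|^2\le\int_C|\nabla f|^2\qquad\hbox{for all }f\in H^1_{loc}(\R^2).
\label{poincare}
\end{equation}
\end{theorem}
\begin{proof}
Apply Lemma \ref{wall} with $c_0=1$, all other $c_\gamma=0$, and $\eta=1/4$. With \eqref{sizes} this gives
\[
\Per(U_1)\le(8\pi+o(1))\,b/\sqrt\beta\le180.
\]
Let $\gamma_1,\gamma_2$ be a reduced basis with $\gamma_1$ shortest. Then
\[
2-o(1)=\|1_{U_1}-1_{U_1}(\cdot-\gamma_1)\|_{L^1}\le|\gamma_1|\Per(U_1).
\]
So $|\gamma_1|\ge1/100$ and $|\gamma_2|\le116$, and the lattices converge along a subsequence. We identify the tori by linear maps tending to the identity. Since $|\gamma_1|<1.1$, we also get $b\ge c\sqrt\beta$ with $c>0$. Together with $\beta\ge\sqrt k\,b$ this gives $\beta\ge c^2k$.

By compactness $U_1$ converges to a set $F\subset\T_m$ of area $1$ and perimeter at most $180$, whose translates partition $\T_m$. Let $\varphi$ be a smooth function on $\T_m$, and put $f=\sum_\gamma(\chi\varphi)(\cdot-\gamma)$. The terms are nonzero on disjoint sets, so the norm and energy of $f$ on $Y$ are those of $\chi\varphi$ on $\T_m$. Also
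\[
E(\chi\varphi)^{1/2}\le\sqrt k\,\|\chi\nabla\varphi\|+O(\sqrt b).
\]
Apply \eqref{split} to $f$, divide by $k$, and pass to the limit. We obtain \eqref{poincare} on $F$ for $\varphi$.

It remains to lift $F$ to the plane. The closed geodesics of $\T_m$ parallel to $\gamma_j$ form a family of transverse length $m/|\gamma_j|>200$. Those meeting $F$ in positive length have transverse measure at most $\Per(F)/2+1/(m|\gamma_j|)<91$. The length of the intersection is a nonnegative function of bounded variation, so its derivative vanishes at almost all of its zeros. For $j=1,2$ we can therefore choose a geodesic whose $\delta$-neighborhood meets $F$ in area $o(\delta^2)$ as $\delta\to0$.

Cut $\T_m$ along these two geodesics and let $C$ be the resulting planar set. A smooth function on $\R^2$ can be cut off within distance $\delta$ of the cuts, and the change in both sides of \eqref{poincare} tends to zero with $\delta$. This proves \eqref{poincare} for smooth $f$, and the general case follows by density.
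\end{proof}

\section{Neighbors and Perimeter of the Limit Tile}
\label{perimeter}

For $\gamma\ne0$ let $I_\gamma$ be the common reduced boundary of $C$ and $C+\gamma$. Let $\ell_\gamma$ be its length, and let $n_\gamma$ be the integral over $I_\gamma$ of the outer normal $n$ of $C$. We call $\gamma$ a {\em neighbor} if $\ell_\gamma>0$. We have $\Per(C)=\sum\ell_\gamma$ and $I_{-\gamma}=I_\gamma-\gamma$. Pairing $I_\gamma$ with $I_{-\gamma}$ in the identity $\int_{\partial^\ast C}x\otimes n={\rm Id}$ gives
\begin{equation}
\frac12\sum_\gamma\gamma\otimes n_\gamma={\rm Id}.
\label{flux}
\end{equation}
In particular the neighbors span $\R^2$. The tile need not be a topological disk, so we find its neighbors using planar duality for conductivity \cite{Keller}.

\begin{lemma}
\label{neighbors}
There is a basis $\gamma_1,\gamma_2$ of $\Gamma$ such that every neighbor is one of $\pm\gamma_1$, $\pm\gamma_2$, $\pm\gamma_3$, where $\gamma_3=\gamma_1+\gamma_2$.
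\end{lemma}
\begin{proof}
We show that any two linearly independent neighbors generate $\Gamma$. This suffices. Indeed, if $\gamma_1,\gamma_2$ are two such neighbors and $p\gamma_1+q\gamma_2$ is another, then $|p|,|q|\le1$. The vectors $\gamma_1\pm\gamma_2$ cannot both be neighbors, and we may change the sign of $\gamma_2$.

Let $\Gamma'$ be generated by two independent neighbors. Put
\[
\sigma(\xi)=\inf\Big\{\int_C|\xi+\nabla f|^2:\ f\hbox{ smooth and $\Gamma'$-periodic}\Big\}.
\]
We claim that $\sigma(\xi)>0$ for $\xi\ne0$. Otherwise choose a neighbor $\gamma\in\Gamma'$ with $\xi\cdot\gamma\ne0$, and let $S=C\cup(C+\gamma)$. By \eqref{poincare} there are smooth $f_j$ with $\nabla f_j\to0$ in $L^2(S)$, with $f_j\to0$ on $C$, and with $f_j\to\xi\cdot\gamma$ on $C+\gamma$. Truncate them at height $|\xi\cdot\gamma|$. The total variation measure of $f_j1_S$ is then at most $|\nabla f_j|1_S\,dx$ plus $|\xi\cdot\gamma|$ times length on $\partial^\ast S$. In the limit, the perimeter measure of $C+\gamma$ is carried by $\partial^\ast S$. This is false, because $I_\gamma$ has positive length and $S$ has density one there.

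Now fix $\xi\ne0$. Along a minimizing sequence $(\xi+\nabla f)1_C$ converges in $L^2(\R^2/\Gamma')$ to a divergence free field $J$, which vanishes off $C$ and satisfies $\int J\cdot\xi=\sigma(\xi)>0$. Its rotation by a right angle is curl free with nonzero mean. It therefore equals $\xi'+\nabla f$ with $\xi'\ne0$ and $f\in H^1(\R^2/\Gamma')$. If there were some $\gamma\in\Gamma\setminus\Gamma'$, this field would vanish on $C+\gamma$. After translation we would get $\sigma(\xi')=0$, contradicting the claim.
\end{proof}

\begin{theorem}{\rm Lower edge of the gap.}\\
\label{loweredge}
We have
\[
\liminf\frac b{\sqrt\beta}\ge\frac3{2\pi}\Per(C)\qquad\hbox{and}\qquad\Per(C)\ge2\sqrt[4]{12}=\Per(\Hex).
\]
Equality in the second bound holds only when $C$ is a regular hexagon.
\end{theorem}
\begin{proof}
For $\gamma=p\gamma_1+q\gamma_2$ put $c_\gamma=e^{2\pi i(p+q)/3}$. By Lemma \ref{neighbors}, tiles with a common boundary carry different values. So the limits of the three sets $U_z$ of Lemma \ref{wall} have total perimeter $m^2\Per(C)$. The first bound follows from that lemma with $d=\sqrt3$, from lower semicontinuity of perimeter, and from $\eta\to0$.

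The second bound is the lattice case of the honeycomb inequality \cite{Choe,Hales}, and here it has a short proof. Let $B$ be the positive definite symmetric matrix with $|B\gamma_j|=1$ for $j=1,2,3$. Then $\det B=\sqrt3/2$, and \eqref{flux} gives
\[
\sqrt[4]{12}=2\sqrt{\det B}\le\tr B=\sum_{j=1}^3B\gamma_j\cdot n_{\gamma_j}\le\tfrac12\Per(C).
\]
If equality holds, then $B$ is scalar and almost every normal of $C$ is a normal of the regular hexagonal Voronoi cell of $\Gamma$. So $C$ and that hexagon have the same area and the same anisotropic perimeter defined by its support function. By uniqueness in Wulff's inequality \cite{FM}, $C$ is a translate of the hexagon.
\end{proof}

\section{Neumann Eigenvalues of Tiles}
\label{neumann}

Weinberger's proof \cite{Weinberger} that the disk maximizes $\mu$ uses Lipschitz test functions on $\R^2$ and applies to every bounded measurable set of unit area. Hence \eqref{poincare} implies
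\begin{equation}
\mu_\ast\le\mu(\Disk).
\label{weinberger}
\end{equation}
For tiles of the triangular lattice we prove the sharp inequality. The final centering step is Weinberger's.

\begin{theorem}{\rm The hexagon is the best tile.}\\
\label{besttile}
Let $C$ be a bounded measurable set whose $\Gamma_\triangle$-translates partition $\R^2$. If \eqref{poincare} holds, then $\mu_\ast\le\mu(\Hex)$.
\end{theorem}

Let $D_6$ be the symmetry group of $\Hex$.

\begin{lemma}
\label{equivariant}
There is a nonzero map $U:\Hex\to\R^2$ that commutes with $D_6$ and whose components are Neumann eigenfunctions for $\mu(\Hex)$.
\end{lemma}
\begin{proof}
A real eigenfunction $u$ for $\mu(\Hex)$ has exactly two nodal domains. Suppose $u$ is even under $x\mapsto-x$. Then each nodal domain contains a path from a point to its negative avoiding the origin, and hence a closed curve with odd winding number about the origin. These two curves are disjoint, so one of them encloses the other nodal domain. It follows that $\mu(\Hex)$ is at least the first Dirichlet eigenvalue of $\Hex$. This contradicts the inequalities of Weinberger and Faber--Krahn.

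So every eigenfunction is odd. The odd irreducible representations of $D_6$ are the standard one and two characters. An eigenfunction belonging to one of these characters is odd across three mirror lines and has at least six nodal domains. Only the standard representation remains.
\end{proof}

We now establish Theorem \ref{besttile}.
\begin{proof}
Let $\gamma_1,\gamma_2$ be shortest lattice vectors at angles $0$ and $\pi/3$. Then $p=(\gamma_1+\gamma_2)/3$ is a vertex of $\Hex$. In the honeycomb, call a segment from a cell center to an edge midpoint a {\em short spoke}, and a segment from a cell center to a vertex a {\em long spoke}. The symmetry group of the honeycomb is generated by reflections in the sides of the triangle $T$ with vertices $0$, $\gamma_1/2$, $p$. Let $F:\R^2\to T$ be the folding map for this group. It sends spokes to the spoke of $T$ of the same kind. For $0\le j\le11$, let $F_j$ fold $\R^2$ by the group $D_6$ onto the sector $j\pi/6\le\arg z\le(j+1)\pi/6$.

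Let $\Sigma_0$ be the ray through $\gamma_1$, which consists of short spokes. Let $\Sigma_1$ be the polygonal path through
\[
0,\quad p,\quad\gamma_1,\quad2p,\quad3p,
\]
continued with period $3p$. It consists of long spokes. Let $\Sigma_{j+2}$ be the rotation of $\Sigma_j$ by $\pi/3$. The twelve paths do not cross. They meet only at cell centers, and $\Sigma_j$ stays within bounded distance of the ray at angle $j\pi/6$. Define
\[
\tilde U=F_j\circ U\circ F\qquad\hbox{between $\Sigma_j$ and $\Sigma_{j+1}$}.
\]
By Lemma \ref{equivariant}, $U$ maps each spoke of $T$ into the line containing it, and $U(0)=0$. So the two definitions along $\Sigma_j$ agree: each gives the point of modulus $|U\circ F|$ on the ray at angle $j\pi/6$. Thus $\tilde U\in H^1_{loc}(\R^2;\R^2)$.

Folding maps are piecewise isometries, so $|\tilde U|=|U|\circ F$ and $|\nabla\tilde U|=|\nabla U|\circ F$ almost everywhere. Both functions are $\Gamma_\triangle$-periodic. For every $t\in\R^2$ it follows that
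\[
\int_{C+t}|\nabla\tilde U|^2=\int_\Hex|\nabla U|^2=\mu(\Hex)\int_\Hex|U|^2=\mu(\Hex)\int_{C+t}|\tilde U|^2.
\]
For large $|x|$ the vector $\tilde U(x)$, when nonzero, makes an angle at most $\pi/6+o(1)$ with $x$. Hence $t\cdot\int_{C+t}\tilde U>0$ for large $|t|$. By Brouwer's theorem $\int_{C+t}\tilde U=0$ for some $t$. Apply \eqref{poincare} to the two components of $\tilde U(\cdot+t)$ and add.
\end{proof}

\section{Optimality of the Honeycomb}
\label{proofH}

We now establish Theorem \ref{honeycomb}.
\begin{proof}
For the upper bounds we may assume $R^H\ge\sqrt k$. Indeed $c_\Disk\ge c_\Hex>1$, since $\mu(\Hex)\ge\pi^2/{\rm diam}(\Hex)^2>6$ by the Payne--Weinberger inequality for convex sets \cite{PW}. Theorems \ref{limittile} and \ref{loweredge} give
\[
\limsup\frac{R^H}{\sqrt k}=\limsup\sqrt{\frac\beta k}\,\frac{\sqrt\beta}b\le\frac{2\pi}3\,\frac{\sqrt{\mu_\ast}}{\Per(C)}\le\frac{\pi\sqrt{\mu_\ast}}{3\sqrt[4]{12}}.
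\]
Part 3 follows from \eqref{weinberger}, and the upper bound in part 1 from Theorem \ref{besttile}. Under the hypothesis of part 2 we must have $\Per(C)=\Per(\Hex)$, so $C$ is a translate of $\Hex$. For a corner $\alpha$ of the Brillouin zone, the first Bloch wave is a multiple of $\Pi\sum e^{i\alpha\cdot\gamma}\chi_\gamma$. This proves part 2.

To construct the crystal, put $w=\pi/\sqrt{k\mu(\Hex)}$ and fix a small $\eta>0$. At a point of a honeycomb edge at distance $s$ from the nearest vertex, draw the centered normal segment of length $\min\{w,\eta\max(s,w)\}$. Let $D$ be the union of these segments, and set $a=1$ on $D$ and $a=k$ elsewhere. The complement of $D$ consists of the translates of a polygon $\Hex_w$. These polygons are uniformly Lipschitz and converge to $\Hex$. So $\mu(\Hex_w)\to\mu(\Hex)$, and their trace constants are bounded.

For quasi-periodic $u$ we have, with norms taken over one period,
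\begin{equation}
\|u\|_{L^2(D)}\le\frac w\pi\|\nabla u\|_{L^2(D)}+K\sqrt w\,\|u\|_{L^2(\partial D)},
\label{wallpoincare}
\end{equation}
where $K$ is independent of $w$. For $s\ge w$ this is the one dimensional inequality on each segment. The part $s\le w$ consists of a junction of size $\eta w$ and three strips of width $\eta w$. There the inequality holds with $O(\eta w)$ in place of $w/\pi$, which suffices for small $\eta$.

If $u$ has mean zero on $\Hex_w$, then \eqref{wallpoincare} and the Poincar\'e and trace inequalities on $\Hex_w$ give
\[
\|u\|^2\le(1+o(1))\Big(\frac{w^2}{\pi^2}\|\nabla u\|^2_{L^2(D)}+\frac{\|\nabla u\|^2_{L^2(\Hex_w)}}{\mu(\Hex)}\Big)=\frac{1+o(1)}{k\mu(\Hex)}E(u).
\]
Mean zero is a single linear constraint, so $\lambda_2(\alpha)\ge(1-o(1))k\mu(\Hex)$ uniformly in $\alpha$.

For the first band take $u=e^{i\alpha\cdot\gamma}$ on $\Hex_w+\gamma$, interpolated linearly across the walls. By scaling, the regions $s\le w/\eta$ can be filled in with energy $O(1)$. The three cells at a vertex carry three points of the unit circle, and the squared distances between these points sum to at most $9$. Hence
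\[
\lambda_1(\alpha)\le(1+o(1))\frac9w\,\frac{\Per(\Hex)}6=(1+o(1))\frac{3\sqrt[4]{12}}w.
\]
Dividing the two bounds gives $R^H\ge(c_\Hex-o(1))\sqrt k$.
\end{proof}

\section{Concentration and the Upper Bound for E-Polarized Waves}
\label{upperE}

\begin{theorem}{\rm Upper bound with remainder.}\\
\label{upperbound}
Consider crystals with $k\to\infty$ and $R^E\ge\Phi(k)-O(1)$. Along a subsequence the lattices converge to a lattice $\Gamma$, and there are constants $D\ge8$ and $\theta>0$ such that
\begin{equation}
R^E\le\Phi(k)+4g(\Gamma)-2\log\frac D8-2(\theta-1-\log\theta)+o(1).
\label{remainder}
\end{equation}
After translation, $\varepsilon(ry)/k\rightharpoonup8D^{-1}(1+|y|^2)^{-2}$ weak-$\ast$, where $r^2=D\log k/(2\pi\theta k)$.
\end{theorem}

\begin{proof}
Write $R=R^E$ and $w=\min_\alpha\lambda_2(\alpha)$. Since the lattices might degenerate, we dilate so that the shortest lattice vector has length $1$. The torus $\T$ then has area $A\ge\sqrt3/2$. Put $W=w\varepsilon/A$, $M=\int_\T W$ and $d\nu=W\,dx/M$. Then $w/A\le W\le wk/A$, and the second periodic eigenvalue gives
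\begin{equation}
M\Var_\nu(f)\le\int_\T|\nabla f|^2.
\label{P}
\end{equation}

Fix $\alpha$ at distance at least a fixed $c>0$ from the reciprocal lattice. For now, take it antiperiodic across the shortest vector. Then
\[
R\le\|\sqrt W\,G_\alpha\sqrt W\|,
\]
where $G_\alpha$ acts by convolution. On quasi-periodic functions $-\Delta\ge c^2$. Applying this and interior regularity to $G_\alpha$ minus a cut-off logarithm gives, uniformly in the lattice,
\begin{equation}
2\pi|G_\alpha(x)|\le\log_+\frac1{\dist(x,\Gamma)}+O(1),\qquad2\pi G_\alpha(x)=\log\frac1{|x|}+g_0+O(|x|)\quad(x\to0).
\label{green}
\end{equation}
Here $g_0$ is bounded and equals $g_\Gamma(\alpha)+\frac12\log A$ in terms of the undilated data. Since $w\le M$, we have $W\le2Mk$. Schur's test now gives $R\le\frac M{4\pi}\log k+O(M)$, and so
\begin{equation}
\liminf M\ge8\pi.
\label{mass}
\end{equation}

{\em Step 1: Concentration.} Let $v$ be the modulus of the first Bloch wave at $\alpha$, with $\int v^2d\nu=1$. Then $\|v\|_{H^1}^2=O(M/R)$. Apply \eqref{P} to $v$ and to $fv$. We find that $v\to1$ in $L^2(\nu)$, and that $\Var_\nu(f)\to0$ uniformly over $f$ with $|f|+|\nabla f|\le1$. So two sets a fixed distance apart cannot both have $\nu$-measure bounded below.

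Cover $\T$ by small sets, arranged in boundedly many families of well separated members. Some family has measure bounded below, and by the preceding observation so has one of its members. A small neighborhood of that member then has measure tending to $1$. Thus there are points $x_\ast$ with $\nu(B(x_\ast,\delta))\to1$ for every $\delta>0$.

{\em Step 2: The profile.} Let $X:\R^2\cup\{\infty\}\to S^2$ be inverse stereographic projection with $X(\infty)=(0,0,1)$. Regard $\nu$ as a measure on $\R^2\cup\{\infty\}$ by placing all mass outside $B(x_\ast,1/4)$ at infinity. Hersch's lemma \cite{Hersch} applies to probability measures with no atom of mass $1/2$ or more. It gives $x_0$ and $r>0$ with
\[
\int X\Big(\frac{x-x_0}r\Big)d\nu=0.
\]
We have $r+|x_0-x_\ast|\to0$, since otherwise the integrand would be nearly a constant unit vector where $\nu$ concentrates. Take $x_0=0$ and put $\ell=\log(1/r)$.

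Interpolate between $X(x/r)$ and $X(\infty)$ on $1/8<|x|<1/5$. This gives $\tilde X:\T\to\R^3$ with
\[
\int|\nabla\tilde X|^2\le8\pi+O(r),\qquad|\tilde X|^2=1+O(r),\qquad\int\tilde X\,d\nu=O(r).
\]
Summing \eqref{P} over the components gives $M\le8\pi+O(r)$. With \eqref{mass} we get $M\to8\pi$.

Let $\nu_\infty$ be a weak limit on $S^2$ of the images of $\nu$ under $X(x/r)$. The same interpolation shows that
\[
8\pi\Var_{\nu_\infty}(f)\le\int_{S^2}|\nabla f|^2\qquad\hbox{for smooth }f.
\]
The coordinate functions $X_j$ have mean zero, and the sum of their three inequalities is an equality. So each $X_j$ is extremal and $8\pi X_j\,d\nu_\infty=-\Delta X_j\,d{\rm area}=2X_j\,d{\rm area}$. Multiplying by $X_j$ and summing shows that $\nu_\infty$ is normalized area. In planar coordinates,
\begin{equation}
r^2W(ry)\,dy\rightharpoonup\frac{8\,dy}{(1+|y|^2)^2},\qquad\hbox{and hence}\qquad D:=\frac{r^2wk}A\ge8-o(1).
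\label{profile}
\end{equation}

{\em Step 3: The background.} Let $h=0$ for $|x|\le\ell r$, let $h=1$ outside $B(0,1/\ell)$, and let $h$ be linear in $\log|x|$ in between. Then $\int|\nabla h|^2=(2\pi+o(1))/\ell$. By \eqref{profile}, $\nu(h\ne0)\to0$. So \eqref{P} and the Cauchy--Schwarz inequality give
\[
(1-o(1))w\le\int Wh^2\le\frac{2\pi+o(1)}\ell,\qquad\Big(\int Wh\Big)^2=o(1/\ell).
\]
In particular $\theta:=w\ell/\pi$ is bounded.

Now sum \eqref{P} over $\tilde X_1$, $\tilde X_2$ and $\tilde X_3+h$. On the support of $h$ we have $\tilde X_3\ge1-o(1)$ and $\|\nabla\tilde X_3\|_{L^2}=O(1/\ell)$. Since $W\ge w/A$, the result is
\[
M+3w\le8\pi+\frac{2\pi}\ell+o(1/\ell).
\]
With $M'=M-w$ this reads
\begin{equation}
\frac{M'\ell}{2\pi}\le4\ell+1-2\theta+o(1).
\label{refined}
\end{equation}

{\em Step 4: The first band.} Put $W'=W-w/A\ge0$ and $d\nu'=W'dx/M'$. Replacing $W$ by $W'$ changes $\|\sqrt W\,G_\alpha\sqrt W\|=\|G_\alpha^{1/2}WG_\alpha^{1/2}\|$ by $O(w)=o(1)$. For fixed $N\ge1$ set
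\[
K_N(x,x')=-\log\min\{\dist_\T(x,x')/r,\ N\}.
\]
By \eqref{green}, $2\pi|G_\alpha(x-x')|\le\ell+g_0+K_N+o(1)$ uniformly. The Hilbert--Schmidt norm therefore gives
\begin{equation}
R\le\frac{M'}{2\pi}\|\ell+g_0+K_N\|_{L^2(\nu'\otimes\nu')}+o(1).
\label{HS}
\end{equation}

First take $N=1$. In the variable $y=x/r$ the measure $\nu'$ has density $O(D)$ and its limit has no atoms. Choose a fixed $s$ such that the pairs with $|y-y'|\le s$ eventually have measure at most $1/100$. Since
\[
K_1\le\log\frac1s+\frac12\,1_{|y-y'|\le s}\log D+\log_+\frac1{|y-y'|\sqrt D},
\]
we get $\|K_1\|\le\frac1{20}\log D+O(1)$. By \eqref{refined}, \eqref{HS} and the definitions of $D$ and $\theta$,
\begin{equation}
R\le4\ell+\tfrac12\log D+O(1),\qquad4\ell=2\log\frac{\pi\theta k}{\ell AD}.
\label{crude}
\end{equation}
Compare this with $R\ge\Phi(k)-O(1)$. We first obtain $\log D=O(\log\log k)$, and hence $\ell\sim\frac12\log k$. Using this in \eqref{crude} shows that $A$, $D$ and $1/\theta$ are bounded. So the lattices, $D$ and $\theta$ converge along a subsequence. The weak-$\ast$ statement follows from \eqref{profile} after undoing the dilation.

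We now choose $\alpha$ converging to a minimizer of $g_\Gamma$ for the limit lattice. Estimate \eqref{HS} holds for this choice too. As $D$ is bounded, $K_N$ is bounded in $L^2(\nu'\otimes\nu')$ and its integral converges to its integral against $\nu_\infty\otimes\nu_\infty$. In planar coordinates $\nu_\infty$ has logarithmic potential $\frac12\log(1+|y|^2)$, so
\begin{equation}
\iint\log|y-y'|\,d\nu_\infty d\nu_\infty=\frac12\int_0^\infty\frac{\log(1+s)}{(1+s)^2}\,ds=\frac12.
\label{energy}
\end{equation}
Expand the norm in \eqref{HS} for large $\ell$, use \eqref{refined}, and let $N\to\infty$. We obtain
\[
R\le4\ell+1-2\theta+4g_0-2+o(1)=2\log\frac{2\pi\theta k}{D\log k}+4g(\Gamma)-2\theta-1+o(1).
\]
This is \eqref{remainder}.
\end{proof}

\section{Optimality of the Fish-Eye Crystal}
\label{lowerE}

\begin{theorem}{\rm Opening the optimal gap.}\\
\label{lowerbound}
On every lattice $\Gamma$ there are crystals with $R^E\ge\Phi(k)+4g(\Gamma)-o(1)$.
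\end{theorem}
\begin{proof}
Fix $0<\theta<1$. Put $w=2\pi\theta/\log k$, $r^2=8/(wk)$ and $\ell=\log(1/r)$, so that $w\ell/\pi\to\theta$. Let $\tau\to\infty$ be the large solution of
\begin{equation}
2w=\frac{2\pi\,{\rm sech}^2\tau}{\tanh\tau+\tau\,{\rm sech}^2\tau}.
\label{tau}
\end{equation}
On a cell $Y$ centered at the origin define the truncated fish-eye
\[
W_0(x)=\frac{8r^2}{(r^2+|x|^2)^2}\,1_{|x|<e^\tau r},\qquad\varepsilon=\max\{1,W_0/w\}.
\]
Then $1\le\varepsilon\le k$. By \eqref{tau}, $M_0=\int W_0=8\pi-2w+o(w)$.

Let $B$ be the disk $|x|<e^{2\tau}r$, and let $u_B$ be the mean of $u$ over $\partial B$. We claim that
\begin{equation}
\int_BW_0|u|^2+2w|u_B|^2\le\int_B|\nabla u|^2
\label{inner}
\end{equation}
on a subspace of codimension one. In the variable $t=\log(|x|/r)$, the $j$th angular mode is governed by the equation
\[
-f''+j^2f=2\,{\rm sech}^2t\,1_{t<\tau}\,f,\qquad t<2\tau.
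\]
For $|j|=1$ there is a positive solution, equal to ${\rm sech}\,t$ for $t\le\tau$ and to a multiple of $\cosh(2\tau-t)$ for $t\ge\tau$. Its derivative vanishes at $2\tau$. So \eqref{inner} holds for all modes with $j\ne0$. For $j=0$ take $\tanh t$, continued linearly past $\tau$. This solution has exactly one zero, and by \eqref{tau} it satisfies $2\pi f'=2wf$ at $2\tau$. By Sturm's theorem it is the second eigenfunction of the radial problem with this Robin condition. The claim follows.

The mean of $u$ over a circle $|x|=s$ in $Y\setminus B$ differs from $u_B$ by at most $\sqrt{\ell/2\pi}\,\|\nabla u\|_{L^2(Y\setminus B)}$, for $s<1$. Poincar\'e's inequality on these circles, on the rest of $Y\setminus B$, and on $B$ then gives
\[
\|u-u_B\|_{L^2(Y)}\le\Big(\sqrt{\frac\ell{2\pi}}+O(1)\Big)\|\nabla u\|_{L^2(Y\setminus B)}+O(e^{2\tau}r)\|\nabla u\|_{L^2(B)}.
\]
Since $\theta<1$, for large $k$ we get
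\[
w\int_Y|u|^2\le2w|u_B|^2+\int_{Y\setminus B}|\nabla u|^2+\ell^{-2}\int_B|\nabla u|^2.
\]
Add this to \eqref{inner} and use $w\varepsilon\le W_0+w$. It follows that $\lambda_2(\alpha)\ge w/(1+\ell^{-2})$ for every $\alpha$.

For the first band, take $\alpha\notin\Gamma^\star$ in the Brillouin zone. The function $G_\alpha(x)-|\alpha|^{-2}e^{i\alpha\cdot x}$ has a regular part that is uniformly smooth near $x=0$, and $|\alpha|^{-2}(1-\cos\alpha\cdot x)\le|x|^2$. Hence, uniformly in $\alpha$,
\[
2\pi\,{\rm Re}\,G_\alpha(x)\ge\log\frac1{|x|}+g(\Gamma)-O(|x|).
\]
Test $\sqrt{W_0}\,G_\alpha\sqrt{W_0}$ on $\sqrt{W_0}$ and use \eqref{energy}:
\[
\frac w{\lambda_1(\alpha)}\ge\frac{M_0}{2\pi}\Big(\ell+g(\Gamma)-\frac12-o(1)\Big)=4\ell-\theta+4g(\Gamma)-2-o(1).
\]
Finally $4\ell=2\log(\pi\theta k/(4\log k))$. Let $\theta\to1$ slowly.
\end{proof}

To compare lattices we use the theorem of B\'etermin, Faulhuber and Steinerberger \cite{BFS}, in the following form, which their proof establishes. Let $L$ be a planar lattice and $L_\triangle$ the triangular lattice of the same density. There is a point $z_L$, independent of $t$, such that
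\begin{equation}
\sum_{\xi\in L}e^{-t|\xi+z_L|^2}\le\min_z\sum_{\xi\in L_\triangle}e^{-t|\xi+z|^2}\qquad\hbox{for all }t>0.
\label{theta}
\end{equation}
The inequality is strict unless $L$ is triangular. This result is used only to identify the lattice that maximizes $g$.

We now establish Theorem \ref{fisheye}.
\begin{proof}
The formula in part 1 follows from Theorems \ref{upperbound} and \ref{lowerbound}, since $D\ge8$ and $\theta-1-\log\theta\ge0$. For fixed $k$, every $\varepsilon$ is a weak-$\ast$ limit of functions with values $1$ and $k$. By Rellich's theorem the eigenvalues converge under such limits, uniformly in $\alpha$. So two phase crystals give the same supremum.

Writing $G_\alpha$ as an integral of the heat kernel gives
\[
g_\Gamma(\alpha)-g_{\Gamma_\triangle}(\alpha')=2\pi\int_0^\infty\Big(\sum_{\xi\in\Gamma^\star}e^{-t|\xi+\alpha|^2}-\sum_{\xi\in\Gamma_\triangle^\star}e^{-t|\xi+\alpha'|^2}\Big)dt.
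\]
By \eqref{theta}, $g(\Gamma)<g(\Gamma_\triangle)$ unless $\Gamma$ is triangular. Theorem \ref{upperbound} allows the lattice to vary, so part 2 follows. For crystals as in part 3, \eqref{remainder} forces $\Gamma$ to be triangular, $D=8$ and $\theta=1$ along every subsequence. This proves part 3.

For a convex rod contained in a fixed cell, $\varepsilon(ry)/k$ is locally within $1/k$ of the indicator function of a union of boundedly many convex sets. Every limit of such functions is an indicator function. By Theorem \ref{upperbound}, $R^E-\Phi(k)$ cannot stay bounded below along any subsequence. This proves part 4.
\end{proof}

\section{Higher Gaps and Open Problems}
\label{concluding}

We use the theorem of Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP}: for every smooth metric on $S^2$, the $j$th nonzero eigenvalue of the Laplacian times the area is at most $8\pi j$. By approximation the bound holds for bounded nonnegative conformal densities.

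We now establish Theorem \ref{universal}.
\begin{proof}
We may assume $R=R_n>1$. Put $w=\min_\alpha\lambda_{n+1}(\alpha)$, $W=w\varepsilon$ and $M=\int_YW$.

Consider on the Riemann sphere the density equal to $W$ on $NY$ and to zero elsewhere. Its eigenvalues are at least the Neumann eigenvalues of $-\Delta u=\lambda Wu$ on $NY$. So at least $\lambda MN^2/8\pi$ Neumann eigenvalues lie in $[0,\lambda]$. For $1/R<\lambda<1$ their number is $nN^2+o(N^2)$, because the integrated density of states does not depend on the boundary condition. Hence
\begin{equation}
M\le8\pi n.
\label{massbound}
\end{equation}

For $\alpha\notin\Gamma^\star$, the operator $S=G_\alpha^{1/2}WG_\alpha^{1/2}$ has $n$ eigenvalues at least $R$, and all others lie in $(0,1]$. Let $P$ be the projection onto the first $n$ eigenvectors. Put $e_\xi=e^{i\xi\cdot x}$ and $p(\xi)=(Pe_\xi,e_\xi)$ for $\xi\in\alpha+\Gamma^\star$. From $RP\le S$ we get
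\begin{equation}
p(\xi)\le\min\Big\{1,\frac M{R|\xi|^2}\Big\}.
\label{diagonal}
\end{equation}
We also have
\[
1-p(\xi)\le(S^{-1}e_\xi,e_\xi)=|\xi|^2\int_YW^{-1}\le|\xi|^2/w.
\]
Taking $|\xi|^2=2M/R$ in the last two displays gives $w\le4M/R$.

Let $Q$ project onto the frequencies with $|\xi|^2>2Mk/R$. Then
\[
\|QPQ\|\le\frac{\|QSQ\|}R\le\frac{wk}{2Mk}\le\frac2R.
\]
As $QPQ$ has rank at most $n$, its trace is at most $2n/R$. Average the identity $n=\sum_\xi p(\xi)$ over $\alpha$, and use \eqref{diagonal} for the remaining frequencies:
\[
n\le\frac1{4\pi^2}\int_{|\xi|^2\le2Mk/R}\min\Big\{1,\frac M{R|\xi|^2}\Big\}d\xi+\frac{2n}R=\frac M{4\pi R}\big(1+\log2k\big)+\frac{2n}R.
\]
With \eqref{massbound} this gives $R\le2\log(2k)+4$.
\end{proof}

We close with what has not been proved. For H-polarization the honeycomb is shown to be asymptotically optimal on the triangular lattice, but over all lattices the factor $c_\Disk/c_\Hex$ remains. Section \ref{proofH} shows that this factor can be removed if the regular hexagon maximizes $\sqrt{\mu_\ast}/\Per(C)$ among the tiles of all lattices. Higher H-polarized gaps are not treated. For higher E-polarized gaps, Theorems \ref{fisheye} and \ref{universal} determine the optimum only up to $O(\log\log k)$. Finally, Theorems \ref{honeycomb} and \ref{fisheye} are asymptotic. The expansion for E-polarization is in powers of $\log k$ and does not decide whether solid rods are optimal at the contrast of optical materials.

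\end{document}
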